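# The q-Whittaker growth model at fixed q: anisotropic KPZ signature, logarithmic fluctuations and the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary (2+1)-dimensional q-Whittaker particle system for every fixed $q\in[0,1)$ and every slope. We compute the speed of growth and prove that its Hessian has negative determinant. We prove that the height gained at a point in time $t$ is asymptotically Gaussian, with variance $Z^2\pi^{-2}\log t+O(1)$ for an explicit $Z$. We also prove that the height function converges to the Gaussian free field on space-like surfaces, in a complex coordinate that is constant along characteristics. For $q>0$ the model is not determinantal, and its bulk fluctuations were previously understood only after a Gaussian limit $q\to1$.

## 1. Introduction

### 1.1 The model

Fix $q\in[0,1)$ and put $[l]=(1-q^l)/(1-q)$. A *row* is a nondecreasing sequence $y\in\mathbb Z^{\mathbb Z}$ with $y_{j+m}=y_j+n$. It describes $m$ particles at the positions $y_j+j$ on a ring of $m+n$ sites. Its *gaps* are $\eta_j=y_{j+1}-y_j$, $j\in\mathbb Z_m$. Write $y\prec y'$ if $y_j\le y_j'\le y_{j+1}$ for all $j$. A configuration is a height function $y(j,r)$, defined up to a global constant, whose rows satisfy $y(\cdot,r)\prec y(\cdot,r+1)$ for all $r\in\mathbb Z$.

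In the q-Whittaker dynamics [BC, CT], the height $y(j,r)$ increases by one at rate
$$
(1-q)\,\frac{[\,y(j+1,r-1)-y(j,r)\,]\;[\,y(j,r)-y(j-1,r)+1\,]}{[\,y(j,r)-y(j,r-1)+1\,]}. \tag{1.1}
$$
All heights $y(j,r')$ with $r'>r$ that were equal to it are pushed up with it.

For $u>0$ define the transfer matrix
$$
\mathsf T(y,y')=\mathbf 1_{y\prec y'}\prod_{j=1}^m\binom{\eta_j}{y_j'-y_j}_{\!q}\,u^{\,y_j'-y_j}.
$$
Let $\Psi(\eta)>0$ and $\Theta$ be its Perron–Frobenius eigenvector and eigenvalue on functions of the gaps. The *Gibbs measure* is the stationary Markov chain of rows with kernel
$$
\mathsf P(y,y')=\frac{\mathsf T(y,y')\Psi(y')}{\Theta\,\Psi(y)}.
$$
It is the limit of the torus measures of [CT] as the number of rows tends to infinity, when the winding sectors are mixed with fugacity $u$. We write $y(j,r,t)$ for the dynamics started from this measure.

### 1.2 Previous results

Wolf [W] predicted that a growth model whose speed $v$, as a function of the slope, satisfies $\det D^2v\le0$ has logarithmic fluctuations in space and time. Such models form the anisotropic KPZ class. The first exact computation for a model in this class is in [PS].

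**The case $q=0$** is determinantal.

- The Gibbs measures are those of [KOS].
- For the packed initial condition, Borodin and Ferrari [BF] proved Gaussian fluctuations of order $\sqrt{\log t}$, and convergence to the Gaussian free field (GFF) on space-like surfaces.
- For the stationary process, Toninelli [T] constructed the infinite system and Chhita and Ferrari [CF] computed its speed. The variance bound $O(\log t)$ was proved in [T, CFT].

**The case $0<q<1$** is not determinantal. Corwin and Toninelli [CT] proved stationarity on the torus. They left open the extension to the infinite lattice and the proof of anisotropic KPZ behaviour. Borodin, Corwin and Toninelli [BCT] first let $q\to1$, which gives linear SDEs, and then found GFF and stochastic heat equation asymptotics; see also [BCF, Ch]. They asked whether any of these results can be proved for general $q$ without taking the SDE limit first.

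**For other interacting dimer and vertex models**, GFF asymptotics are known for weak interactions [GMT]. They are also known for the six-vertex model at zero slope [DKLM, OA]. These results are static and do not cover the present model.

### 1.3 Results

Put $\rho=n/m$ and $a=(1-q)/u$. For $Q\in(0,\pi)$ let
$$
\kappa(\xi)=\frac{1-q^2}{1-2q\cos\xi+q^2},\qquad \mathcal Kf(\xi)=\frac1{2\pi}\int_{-Q}^Q\kappa(\xi-\xi')f(\xi')\,d\xi'.
$$
Define the dressed function $f^{\rm dr}$ by $f^{\rm dr}=f+\mathcal Kf^{\rm dr}$, and set
$$
V_f=\frac{f^{\rm dr}}{1^{\rm dr}},\qquad \langle f\rangle=\frac1{2\pi}\int_{-Q}^Qf\,1^{\rm dr}.
$$
Choose the unique $Q$ with $\langle1\rangle=\rho$. With $f_s(\xi)=u/(u+e^{i\xi})$ and $f_v(\xi)=ae^{i\xi}$, put
$$
Z=1^{\rm dr}(Q),\qquad s=\langle f_s\rangle,\qquad v=\langle f_v\rangle,\qquad \tau=V_{f_s}(Q),\qquad \sigma=V_{f_v}(Q).
$$
We will see that $\operatorname{Im}\tau<0<\operatorname{Im}\sigma$. For $q=0$ one has $Z=1+\rho$.

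For a space-time point $p=(j,r,t)$ let
$$
\zeta(p)=j+\tau r+\sigma t .
$$
Two points are *space-like* if $(r-r')(t-t')\le0$. This includes any two points at the same time and any two points on the same row.

Throughout, $q$ and $u$ are fixed, $m$ is large, and $\rho$ lies in a compact subset of $(0,\infty)$. Constants depend only on $q$, $u$ and this compact set. In limit statements, $n/m$ is assumed to converge.

**Theorem 1 (speed and signature).** *The process is well defined and its gradients are stationary. Its mean slope is $(\rho,s+O(1/m))$ and its mean speed is $v+O(1/m)$. The map $(\rho,u)\mapsto(\rho,s)$ is a diffeomorphism onto the set $\{0<s<\rho\}$ of all nondegenerate slopes. As a function of the slope, $v$ satisfies*
$$
\det D^2v<0\quad\text{everywhere},\qquad\qquad \sigma=\partial_\rho v+\tau\,\partial_sv .
$$

The last identity says that $\zeta$ is constant along the characteristics of $\partial_ty=v(\nabla y)$. By stationarity we may take time to be two-sided.

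**Theorem 2 (logarithmic fluctuations).** *Let $p,p'$ be space-like, with $|j-j'|\le m/2$ and $\ell=|p-p'|\ge2$. Then*
$$
\operatorname{Var}\big(y(p)-y(p')\big)=\frac{Z^2}{\pi^2}\log\min(\ell,m)+O\Big(1+\frac\ell m\Big).
$$
*If $\ell\to\infty$ and $\ell\le m$, then the centred increment divided by $\sqrt{\log\ell}$ converges in law to $\mathcal N(0,Z^2/\pi^2)$.*

In particular, this applies to $y(0,0,t)-y(0,0,0)$.

A space-like surface is specified by a nondecreasing function $R$ and a nonincreasing function $T$ with $R(x_2)-T(x_2)=x_2$. The choice $T=0$ gives the interface at a fixed time. For $x\in\mathbb R^2$ put
$$
Y_\ell(x)=(y-\mathbb Ey)\big(\lfloor\ell x_1\rfloor,\lfloor\ell R(x_2)\rfloor,\ell T(x_2)\big),\qquad \zeta(x)=x_1+\tau R(x_2)+\sigma T(x_2).
$$

**Theorem 3 (Gaussian free field).** *Let $\ell\to\infty$ and $\ell/m\to0$, at arbitrary rates. For every $f\in C_c^\infty(\mathbb R^2)$ with $\int f=0$, the variable $\int fY_\ell$ converges in law, together with its variance, to a centred Gaussian of variance*
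$$
-\frac{Z^2}{2\pi^2}\iint f(x)f(x')\log|\zeta(x)-\zeta(x')|\,dx\,dx'.
$$

**Theorem 4 (infinite lattice).** *As $m\to\infty$ the processes are tight. Every limit point is a stationary, translation-invariant solution of the q-Whittaker dynamics on $\mathbb Z^2$, with Gibbs marginals, slope $(\rho,s)$ and speed $v$. It satisfies the convergences in law of Theorems 2 and 3.*

These theorems settle the problem stated in [CT], with the infinite system obtained as a subsequential limit. They also give a positive answer to the question of [BCT].

We do not prove that the limit point is unique, and we do not treat time-like pairs of points. Thus the fixed-$q$ analogue of the heat equation limit of [BCT] along a characteristic remains open. In view of [CET], logarithmic corrections are expected there.

### 1.4 Method

A single row evolves as a Markov chain whose spectrum is given by the Bethe ansatz. Feynman's sum rule argument [F] then bounds the variance of each Fourier mode of the height from above. Equality would mean that the mode is an eigenfunction of the chain.

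Independently, we compute the *sum* of all these variances from a determinant of Slavnov type [S]. It agrees with the sum of the upper bounds up to $O(1)$, so the bound is nearly attained at some scale. A locality estimate carries this to all larger scales. The large-scale dynamics of a row is therefore linear, and a martingale argument gives Gaussianity.

The constant $Z^2$ is the Luttinger parameter predicted for Bethe ansatz systems in physics [H, KBI]. None of those predictions is used in the proofs.

## 2. The speed of growth

The operator $\mathcal K$ is symmetric, preserves positivity, and has norm less than one on $L^\infty[-Q,Q]$. By the Neumann series, $\langle1\rangle$ increases continuously from $0$ to $\infty$ as $Q$ goes from $0$ to $\pi$. Moreover,
$$
\kappa(\xi-\xi')-\kappa(\xi+\xi')=\tfrac{4q}{1-q^2}\sin\xi\,\sin\xi'\;\kappa(\xi-\xi')\,\kappa(\xi+\xi'). \tag{2.1}
$$
So if $f$ is odd and nonnegative on $(0,\pi)$, then $f^{\rm dr}\ge f$ there. This gives $\operatorname{Im}\tau<0<\operatorname{Im}\sigma$.

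Differentiating the equation for $f^{\rm dr}$ gives
$$
\begin{aligned}
(1-\mathcal K)(f^{\rm dr})'&=f'-\frac1{2\pi}\sum_\pm\pm\,\kappa(\cdot\mp Q)f^{\rm dr}(\pm Q),\\
(1-\mathcal K)\,\partial_Qf^{\rm dr}&=\frac1{2\pi}\sum_\pm\kappa(\cdot\mp Q)f^{\rm dr}(\pm Q).
\end{aligned}\tag{2.2}
$$
Integrate both identities against $1^{\rm dr}$, using $2\pi\langle f\rangle=\int_{-Q}^Qf^{\rm dr}$ and $\mathcal K1^{\rm dr}(\pm Q)=Z-1$. The result is
$$
\langle f'\rangle=\frac{Z^2}{2\pi}\big(V_f(Q)-V_f(-Q)\big),\qquad \partial_Q\langle f\rangle=\frac{Z^2}{2\pi}\big(V_f(Q)+V_f(-Q)\big). \tag{2.3}
$$
In particular $dQ/d\rho=\pi/Z^2=:A$, and
$$
v=\frac{Z^2}{\pi}\operatorname{Im}\sigma. \tag{2.4}
$$

If $f^{\rm dr}(\pm Q)=0$, then (2.2) gives $\partial_Qf^{\rm dr}=0$ and $(f^{\rm dr})'=(f')^{\rm dr}$. Hence, for $f,g$ of the same parity and $c=f^{\rm dr}(Q)/g^{\rm dr}(Q)$,
$$
\frac d{dQ}\,\frac{f^{\rm dr}(Q)}{g^{\rm dr}(Q)}=\frac{(f^{\rm dr}-cg^{\rm dr})'(Q)}{g^{\rm dr}(Q)}=\frac{(f'-cg')^{\rm dr}(Q)}{g^{\rm dr}(Q)}. \tag{2.5}
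$$
Taking $g=1$ and using (2.3) gives $\partial_\rho^2\langle f\rangle=A^2\langle f''\rangle$ for even $f$. For odd $f$ both sides vanish.

**Proof of the statements about $s$ and $v$ in Theorem 1.** Use the coordinates $\rho$ and $b=\log u$. Both $f=f_s$ and $f=f_v$ satisfy $\partial_bf=if'$ and $f(-\xi)=\overline{f(\xi)}$. Therefore $F=\langle f\rangle$ satisfies
$$
V_f(Q)=F_\rho-iAF_b,\qquad F_{\rho\rho}+A^2F_{bb}=0. \tag{2.6}
$$
In particular $s_b>0$. Since $s\to0$ as $u\to0$ and $s\to\rho$ as $u\to\infty$, the slope map is a diffeomorphism.

Now regard $v$ as a function of $(\rho,s)$. The chain rule and (2.6) give
$$
\sigma=\partial_\rho v+\tau\partial_sv,\qquad \partial_\rho^2v+2\operatorname{Re}\tau\;\partial_\rho\partial_sv+|\tau|^2\partial_s^2v=0 .
$$
The second identity is a harmonicity relation of the kind found in [BT]. As $\tau\notin\mathbb R$, it implies $\det D^2v<0$ unless $D^2v=0$.

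To exclude $D^2v=0$, put $E(\rho)=\langle\cos\rangle$, so that $v=aE$ and $\partial_sv=-aE/s_b$. It suffices to show that
$$
\mathcal W:=E^2\,\partial_\rho(s_b/E)>0
$$
in the coordinates $(\rho,b)$. By (2.6), $E''=-A^2E$ and $\mathcal W_\rho=A^2E^2(1-\partial_b^2)(s_b/E)$. Thus
$$
\partial_\rho\big(A^{-2}E^{-2}\mathcal W_\rho\big)+E^{-2}(\mathcal W_{bb}-\mathcal W)=0. \tag{2.7}
$$
Let $\varphi=1/(2\cosh b+2\cos\xi)$ and $\psi=\varphi\sin\xi=-\operatorname{Im}f_s$. We have $E=Z\sin^{\rm dr}(Q)/\pi$ and $s_b=Z\psi^{\rm dr}(Q)/\pi$. So (2.5) gives
$$
\pi\mathcal W=\big((\psi^{\rm dr})'\sin^{\rm dr}-\psi^{\rm dr}(\sin^{\rm dr})'\big)(Q).
$$

In the rest of this proof, constants depend only on $q$. On odd functions, $\mathcal K$ has $L^2$ norm at most $q$. Together with (2.1), this shows that on $(0,\pi)$
$$
\sin^{\rm dr}=(1+\alpha_1)\sin,\qquad 0\le\alpha_1\le C,\qquad|\alpha_1'|\le C\sin .
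$$
Next, $\int_0^Q\psi^{\rm dr}\sin=\int_0^Q\psi\sin^{\rm dr}\le C/\cosh b$. So (2.1) also gives
$$
\psi^{\rm dr}=(\varphi+\alpha_2)\sin,\qquad |\alpha_2|+|\alpha_2'|/\sin\le C/\cosh b\le C'\varphi .
$$
Since $\varphi'=2\varphi^2\sin\xi$, we obtain
$$
\pi\mathcal W\ge\sin^3Q\;\varphi(Q)\big(2\varphi(Q)-C\big).
$$
The negative part of the right side tends to zero as $Q\to0$, as $Q\to\pi$, and as $|b|\to\infty$, uniformly in the other variable. Equation (2.7) forbids a negative interior minimum, so $\mathcal W\ge0$. The right side is positive for $b=0$ and $Q$ near $\pi$. By the strong maximum principle, $\mathcal W>0$ everywhere. ∎

## 3. The spectrum

### 3.1 Bethe ansatz

Write $\mathsf T=\sum_{l=0}^nu^l\mathsf E_l$. We let these operators act on functions of the gaps, in the space $\ell^2(w)$ with $w(\eta)=\prod_j1/[\eta_j]!$. The operator $S=\mathsf E_n$ is the shift, $Sf(\eta)=f(\eta_{\cdot+1})$.

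If $c=y'-y$, then $\eta'_j=\eta_j-c_j+c_{j+1}$, and
$$
w(\eta)\prod_j\binom{\eta_j}{c_j}_q=w(\eta')\prod_j\binom{\eta'_j}{c_{j+1}}_q .
$$
It follows that $\mathsf E_l^*=\mathsf E_{n-l}S^{-1}$.

Let $\theta(\xi)=\int_0^\xi\kappa$, so that $e^{i\theta(\xi)}=(e^{i\xi}-q)/(1-qe^{i\xi})$. For $\mu\in\mathbb R^n$ consider the equations
$$
\Phi(\xi_j)=2\pi\Big(j-\frac{n+1}2+\mu_j\Big),\qquad\text{where }\ \Phi(\xi)=m\xi+\sum_{l=1}^n\theta(\xi-\xi_l). \tag{3.1}
$$
Their Jacobian is the symmetric matrix
$$
G_{jl}=\Phi'(\xi_j)\delta_{jl}-\kappa(\xi_j-\xi_l).
$$
It equals $m$ times the identity plus a graph Laplacian. So (3.1) is the critical point equation of a uniformly convex function and has a unique solution. Also, $mG^{-1}$ is a symmetric stochastic matrix. Thus $\mu\mapsto\xi$ is $2\pi/m$-Lipschitz in both $\ell^1$ and $\ell^\infty$.

Encode $\eta$ by the partition $\mathbf l=(l_1\ge\dots\ge l_n)$ that has $\eta_{-1-l}$ parts equal to $l$, for $0\le l\le m-1$. The Hall–Littlewood polynomial is
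$$
R_{\mathbf l}(z)=\sum_{\text{permutations of }z}z_1^{l_1}\cdots z_n^{l_n}\prod_{j<j'}\frac{z_j-qz_{j'}}{z_j-z_{j'}}.
$$
The next lemma is due to van Diejen [vD1]; see also [Ko]. We recall its proof to fix conventions.

**Lemma 3.1.** *Let $\mu$ run over the integer vectors with $0\le\mu_1\le\dots\le\mu_n<m$, and put $z_j=e^{i\xi_j}$. The functions $\eta\mapsto R_{\mathbf l}(z)$ form an orthogonal basis of $\ell^2(w)$. They are eigenvectors of $\mathsf T$ with eigenvalues $\prod_j(1+uz_j)$.*

*Proof.* The function $\Phi$ is increasing and $\Phi(\xi+2\pi)=\Phi(\xi)+2\pi(m+n)$. Hence $\xi_1<\dots<\xi_n<\xi_1+2\pi$. Replacing $\xi$ by $(\xi_2,\dots,\xi_n,\xi_1+2\pi)$ replaces $\mu$ by $(\mu_2,\dots,\mu_n,\mu_1+m)$. So the listed labels give $\binom{m+n-1}n$ different sets $z$, and this number is the dimension.

Exponentiating (3.1) gives
$$
z_j^m\prod_{l\ne j}(qz_l-z_j)=\prod_{l\ne j}(z_l-qz_j). \tag{3.2}
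$$
This implies, term by term, that $R_{(m,l_2,\dots,l_n)}(z)=R_{(l_2,\dots,l_n,0)}(z)$. With this identification, the Pieri rule [M, III (3.2)] is the eigenvalue equation for $\mathsf T$. The vectors are nonzero because $R_{\mathbf 0}=[n]!$. Their joint eigenvalues are distinct, so they form a basis. The $\mathsf E_l$ therefore commute with each other and with their adjoints, which gives orthogonality. ∎

We call these vectors *states*. A state may be labelled by any of the equivalent vectors $\mu$ in the proof.

Let $\xi^0$ be the solution for $\mu=0$, and put $z^0_j=e^{i\xi_j^0}$. Let $\varpi=\frac1{2\pi}1^{\rm dr}\mathbf 1_{[-Q,Q]}$. The odd function $\xi+\int\theta(\xi-\xi')\varpi(\xi')\,d\xi'$ has derivative $1^{\rm dr}$. So the quantiles $\bar\xi_j$ defined by $\int_{-Q}^{\bar\xi_j}\varpi=(j-\frac12)/m$ solve (3.1) with some $\mu_j=O(1)$. By the Lipschitz bound,
$$
|\xi_j^0-\bar\xi_j|\le C/m,\qquad \sum_jf(\xi_j^0)=m\langle f\rangle+O(\operatorname{Lip}f). \tag{3.3}
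$$

Put $H=a\mathsf E_1$ and $v_m=\frac am\sum_jz_j^0=v+O(1/m)$. The number $v_m$ is real by symmetry. For each state, write the eigenvalue of $H$ as $mv_m+\lambda$, and that of $S$ as $e^{ik}$ with $k\in(-\pi,\pi]$. Put $\omega=-\operatorname{Re}\lambda$.

### 3.2 Low-lying states

**Lemma 3.2.** *The vector $\Psi$ is the state $\mu=0$. There is $\delta_0>0$ such that every state in $\mathsf L=\{|\lambda|\le\delta_0\}$ has a label $\mu$ with the following properties. Put $P_\pm=\frac{2\pi}m\sum_j\mu_j^\pm$ and $P=P_++P_-$. Then $P\le C\omega$ and $k=P_+-P_-$. For $g$ smooth on $(-\pi,\pi)$,*
$$
\sum_j\big(g(\xi_j)-g(\xi_j^0)\big)=V_{g'}(Q)P_+-V_{g'}(-Q)P_-+O_g(P^2). \tag{3.4}
$$

*Proof.* Consider all states with $\omega\le1$. The terms $o(1)$ below are uniform over these states, by compactness.

*Step 1: the roots condense on $\varpi$.* Let $\varsigma$ be a limit point of $\frac1m\sum_j\delta_{\xi_j}$ on the circle. It has mass $\rho$, and $\int\cos\,d\varsigma\ge\langle\cos\rangle$. Between cyclically consecutive roots, $\Phi$ increases by at least $2\pi$. Hence $\varsigma$ has a density, and $\varsigma\le(1+\kappa*\varsigma)/2\pi$.

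The function $\epsilon(\xi)=\int_Q^\xi\sin^{\rm dr}$ is negative for $|\xi|<Q$ and positive for $Q<|\xi|\le\pi$. It vanishes at $\pm Q$, so $\epsilon-\mathcal K\epsilon=\text{const}-\cos$. Therefore
$$
\text{const}\cdot\rho-\int\cos\,d\varsigma=\int_{|\xi|>Q}\epsilon\,\varsigma+\int_{-Q}^Q\epsilon\Big(\varsigma-\frac{\kappa*\varsigma}{2\pi}\Big)\ge\frac1{2\pi}\int_{-Q}^Q\epsilon .
$$
Equality holds exactly when $\varsigma=\varpi$. Since $\int\cos\,d\varsigma\ge\langle\cos\rangle$, we conclude that $\varsigma=\varpi$.

Take the roots in $(-\pi,\pi]$, in increasing order. Then $\sum|\xi_j-\xi_j^0|=o(m)$. By (3.1), $\sum|\mu_j|=o(m^2)$ and $|\mu_j|\le Cm$. As $\mu$ is monotone, $\mu_*=\mu_{\lceil n/2\rceil}=o(m)$.

Put $\tilde\mu=\mu-\mu_*$. This shifts every root by $-2\pi\mu_*/m$. Define $\tilde\lambda$, $\tilde\omega$ and $P$ from $\tilde\mu$. Then $P=o(m)$.

*Step 2: interpolation.* Let $\xi(t)$ solve (3.1) with label $t\tilde\mu$, for $0\le t\le1$. Then $\dot\xi=2\pi G^{-1}\tilde\mu$, and so
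$$
\sum_j|\dot\xi_j|\le P,\qquad|\dot\xi_j|\le C,\qquad\Phi'(\xi_j)\,\dot\xi_j=2\pi\tilde\mu_j+O(P). \tag{3.5}
$$
The definition of $V_f$ can be written as
$$
V_f(\xi)+\int\kappa(\xi-\xi')\big(V_f(\xi)-V_f(\xi')\big)\varpi(\xi')\,d\xi'=f(\xi).
$$
By (3.3) and (3.5), $G$ maps the vector $(V_f(\xi_j))_j$ to $(mf(\xi_j)+O(1+P))_j$. Hence, for smooth periodic $g$,
$$
\sum_j\big(g(\xi_j(1))-g(\xi_j^0)\big)=\frac{2\pi}m\sum_j\tilde\mu_j\int_0^1V_{g'}(\xi_j(t))\,dt+O\Big(\frac{P(1+P)}m\Big). \tag{3.6}
$$

*Step 3: $\tilde\omega\ge cP$.* Take $g=-\cos$, and recall that $V_{\sin}\ge c\sin$ on $[0,\pi]$. If $\tilde\mu_j>0$, then $j>n/2$, and $\dot\xi_j\ge-o(1)$ by (3.5). So $\xi_j(t)\in[-o(1),\pi+o(1)]$, and the integral in (3.6) is at least $-o(1)$.

If also $j\ge3n/4$, the path starts in $[c,Q+o(1)]$ and has bounded speed. The integral is then at least $c$. By monotonicity, these indices carry at least a third of $\sum_j\tilde\mu_j^+$. The negative labels are handled symmetrically. Hence $\tilde\omega\ge cP$.

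*Step 4: the shift vanishes.* By (3.5), $|\tilde\lambda|\le aP=o(m)$. Therefore
$$
|mv_m+\tilde\lambda|\le mv_m-\tilde\omega+\frac{|\tilde\lambda|^2}{2mv_m}\le mv_m-\frac{cP}2 .
$$
Since $mv_m+\lambda=e^{2\pi i\mu_*/m}(mv_m+\tilde\lambda)$, this gives $P\le C\omega$.

The positive vector $\Psi$ is also the Perron–Frobenius vector of $H$, so it has $\omega\le0$. This forces $P=0$ and then $\mu_*=0$. For a state in $\mathsf L$,
$$
mv_m\,|e^{2\pi i\mu_*/m}-1|\le|\lambda|+|\tilde\lambda|\le C\delta_0 .
$$
So $\mu_*=0$ if $\delta_0$ is small.

*Step 5: the expansion.* Summing (3.1) gives $k=P_+-P_-$. If $\mu_j>0$, monotonicity gives $n-j\le mP$, and hence $|\xi_j(t)-Q|\le CP$. The same holds near $-Q$ if $\mu_j<0$. Also $P\ge2\pi/m$ unless $P=0$. Now (3.6) gives (3.4). Periodicity of $g$ is not needed, since for small $\delta_0$ all roots stay away from $\pm\pi$. ∎

Normalise $\Psi$ so that $w\Psi^2$ is a probability measure. This is the stationary law of the gaps under $\mathsf P$. Multiplication by $\Psi$ identifies $L^2(w\Psi^2)$ with $\ell^2(w)$, and we use this identification freely.

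## 4. The stationary process

The operator $\mathcal L=\Psi^{-1}(H-mv_m)\Psi$ generates a Markov chain on rows that preserves $w\Psi^2$. In this chain, $y_j$ increases by one at rate
$$
\mathsf r_j=a[\eta_j]\,\frac{\Psi(y+e_j)}{\Psi(y)},\qquad\text{and}\qquad\sum_{j\in\mathbb Z_m}\mathsf r_j=mv_m .
$$
The reversal of $\mathsf P$ is
$$
\mathsf P^*(y',y)=\frac{w(y)\Psi(y)\,\mathsf T(y,y')}{\Theta\,w(y')\Psi(y')}.
$$
By Lemma 3.1, $\mathsf E_1$ commutes with each $\mathsf E_l^*$ on functions of the gaps. A row is determined by its gaps and by $\sum_{j=1}^my_j$, which each of these operators changes by a fixed amount. So $\mathcal L\mathsf P^*=\mathsf P^*\mathcal L$ on rows as well.

The rate (1.1) is at most $(1-q)^{-1}$. Give each site a Poisson clock of this rate, with independent uniform marks that decide whether a ring is accepted. A *solution* is a height process that updates by the stated rule at each ring and has no other jumps. Let $s_m>0$ be the mean vertical slope of the Gibbs measure.

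**Proposition 4.1.** *There is an almost surely unique solution started from the Gibbs measure such that $y(j,r,t)/r\to s_m$ as $r\to-\infty$, for every $t$. It is stationary. Given the rows $\ge r$ up to time $t$, row $r$ continues as the $\mathcal L$-chain, and $y(\cdot,r-1,t)$ has law $\mathsf P^*(y(\cdot,r,t),\cdot)$.*

*Proof.* For existence we use the intertwining construction of [BF, BO].

*Two rows.* Let $\mathcal G$ be the generator on pairs $y\prec y'$ in which $y$ follows $\mathcal L$ and $y'$ follows the q-Whittaker rule. Let $\Gamma(y',\cdot)$ be the law of $(y,y')$ when $y\sim\mathsf P^*(y',\cdot)$. We claim that $\Gamma\mathcal G=\mathcal L\Gamma$. Consider the entry from $y'$ to $(\tilde y,y'+e_j)$.

If $\tilde y\prec y'$, equality holds because
$$
\mathcal L(y',y'+e_j)\,\frac{\mathsf P^*(y'+e_j,\tilde y)}{\mathsf P^*(y',\tilde y)}=au\,\frac{[\tilde y_{j+1}-y_j']\,[\eta'_{j-1}+1]}{[y'_j-\tilde y_j+1]},
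$$
which is the rate (1.1).

Otherwise $\tilde y_j=y_j'+1$, and the move is a push. The two entries are then $(\mathsf P^*\mathcal L)(y',\tilde y)$ and $(\mathcal L\mathsf P^*)(y',\tilde y)$, each of which has a single term. They agree by commutation.

The remaining entry, to $(\tilde y,y')$, follows by summing over the upper row and using commutation again. This proves the claim.

By the Markov function theorem [RP], if the pair starts from $\Gamma(y',\cdot)$, then $y'$ is an $\mathcal L$-chain. Moreover, given the history of $y'$ up to time $t$, the row $y(t)$ has law $\mathsf P^*(y'(t),\cdot)$.

*All rows.* Start the rows $\ge-N$ from the Gibbs measure. Run row $-N$ by $\mathcal L$ and the others by their clocks. By the two-row result these laws are consistent in $N$, so they define a process on all rows.

Given row $r$ up to time $t$, the higher rows up to time $t$ are conditionally independent of the lower rows and of the future of row $r$. This proves the conditional statements. Stationarity and the slope condition follow. The slope condition excludes infinite stacks of equal heights, so every jump is caused by a ring.

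*Uniqueness.* It suffices to treat a time interval $[0,t_0]$ with $mt_0/(1-q)<s_m$. Let $N(r,l)$ count the rings in rows $r-l,\dots,r$ during this interval. Call $r$ a *barrier* if
$$
N(r,l)\le\min_j\big(y(j,r,0)-y(j,r-l,0)\big)\qquad\text{for all }l\ge0 .
$$
By the ergodic theorem this inequality holds for all large $l$. Deleting the rings in finitely many rows makes it hold for all $l$. So barriers have positive probability, and they occur at arbitrarily negative $r$.

Suppose that $y(j,r)$ moves, where $r$ is a barrier. Its first jump is caused by a ring at some $(j,r-l_1)$. If that site has moved before, its last jump was caused by an earlier ring at some $(j,r-l_2)$, with $l_2\ge l_1$ and height one lower. Continue in this way.

If the chain stops after $N$ rings, then $y(j,r,0)-y(j,r-l_N,0)=N-1<N(r,l_N)$. This is impossible at a barrier. If it never stops, then $l_N\to\infty$ and $y(j,r-l_N,t_0)\ge y(j,r,0)-N(r,l_N)$. This contradicts the slope condition. So barriers do not move, and the clocks determine the evolution above each of them. ∎

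Decompose a row as
$$
y_j=\rho j+\bar y+\phi_j,\qquad\sum_{j\in\mathbb Z_m}\phi_j=0 .
$$
Here $\phi_j$ is a centred function of the gaps. In time, $m\bar y$ is a Poisson process of rate $mv_m$. In the variable $r$, its increments are independent, with generating function $x\mapsto\prod_j(1+uxz_j^0)/(1+uz_j^0)$.

By (3.3), $s_m=s+O(1/m)$. This completes the proof of Theorem 1. The same formulas show that
$$
\operatorname{Var}\big(\bar y(r,t)-\bar y(r',t')\big)\le C\big(|r-r'|+|t-t'|\big)/m. \tag{4.1}
$$
These increments are uncorrelated with every $\phi_j$, since the covariance does not depend on $j$ and sums to zero over $j$.

Write $p\preceq p'$ if $r'\le r$ and $t'\ge t$. By Proposition 4.1, the gaps seen from a sequence of points that increases for $\preceq$ form a Markov chain. Its transition operators are
$$
\Pi=S^{j'-j}(\mathsf P^*)^{r-r'}e^{(t'-t)\mathcal L}.
$$
Put $\Delta=\zeta(p')-\zeta(p)$, so that $\operatorname{Im}\Delta\ge c(|r-r'|+|t-t'|)$. Apply (3.4) to $ae^{i\xi}$ and to $\log(1+ue^{-i\xi})$. On $\mathsf L$ the eigenvalues satisfy
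$$
\omega=P\operatorname{Im}\sigma+O(P^2),\qquad\Pi=\exp\big(ik\operatorname{Re}\Delta-P\operatorname{Im}\Delta+O(P^2\operatorname{Im}\Delta)\big). \tag{4.2}
$$
Decrease $\delta_0$ so that the two error terms are at most $\frac14P\operatorname{Im}\sigma$ and $\frac14P\operatorname{Im}\Delta$.

## 5. The variance of one height

**Proposition 5.1.** $\displaystyle\mathbb E\phi_0^2=\frac{Z^2}{2\pi^2}\log m+O(1).$

In this section $z$, $\xi$ and $\Phi$ refer to the state $\mu=0$, and $\xi_{jl}=\xi_j-\xi_l$.

We have $\phi_0=-|\mathbf l|/m+\text{const}$, where $|\mathbf l|=\sum_jl_j$. Put $\mathcal S(x)=\sum_\eta w(\eta)\Psi(\eta)R_{\mathbf l}(x)$. By homogeneity of $R_{\mathbf l}$,
$$
\mathbb Ee^{i\alpha|\mathbf l|}=\mathcal S(e^{i\alpha}z)/\mathcal S(z). \tag{5.1}
$$
The next lemma is a form of Slavnov's formula [S]. We do not need its normalising constant, which is related to the Gaudin norm [vD2]. This allows a short proof.

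**Lemma 5.2.** *The polynomial $\mathcal S(x)$ is a constant multiple of $\det[M_l(x_j)]\big/\prod_{j<l}(x_j-x_l)$, where*
$$
M_l(x)=\frac{\prod_{j\ne l}(z_j-qx)-x^m\prod_{j\ne l}(qz_j-x)}{z_l-x}.
$$

*Proof.* By (3.2), $M_l$ is a polynomial of degree at most $m+n-2$. So both expressions are symmetric polynomials of degree less than $m$ in each variable. The $R_{\mathbf l}$ span this space. By Lemma 3.1, such a polynomial is determined by its values at the sets $z'$ that label the states.

By orthogonality, $\mathcal S(z')=0$ for $z'\ne z$. The determinant is nonzero at $z$, by (5.2) below. It remains to show that the determinant vanishes at each $z'\ne z$.

Let $N_z(x)=\prod_j(z_j-x)$. By (3.2),
$$
t_z(x)=\frac{N_z(qx)+x^m\prod_j(qz_j-x)}{N_z(x)}
$$
is a polynomial, and so is $t_{z'}$. Write $N_{z'}(x)/N_z(x)=1+\sum_lc_l/(z_l-x)$, where $c\ne0$. We have
$$
\frac{(1-q)x}{(z_l-x)(z_l-qx)}=\frac1{z_l-x}-\frac1{z_l-qx},\qquad\frac{(1-q)x}{(z_l-x)(qz_l-x)}=\frac q{qz_l-x}-\frac1{z_l-x}.
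$$
These identities give
$$
(1-q)x\sum_lc_lM_l(x)=N_{z'}(x)\big(t_z(x)-t_{z'}(x)\big).
$$
Hence $c$ is a null vector of $[M_l(z_j')]$. ∎

**Proof of Proposition 5.1.** Put
$$
\gamma(\xi)=\cot\frac\xi2-\frac{2q\sin\xi}{1-2q\cos\xi+q^2},\qquad\beta_j=\Phi(\xi_j+\alpha)-\Phi(\xi_j).
$$
For $x_j=e^{i\alpha}z_j$, equation (3.1) and the same partial fractions give
$$
\begin{aligned}
M_l(x_j)&=\frac{N_z(qx_j)\,e^{i\beta_j/2}}{(1-q)\,x_jz_l}\;G_{jl}(\alpha),\\
G_{jl}(\alpha)&=\gamma(\xi_{jl}+\alpha)\sin\frac{\beta_j}2-\kappa(\xi_{jl}+\alpha)\cos\frac{\beta_j}2 .
\end{aligned}\tag{5.2}
$$
Here $G(0)$ is the positive definite matrix $G$ of Section 3.

The modulus of the Vandermonde determinant does not depend on $\alpha$. The function $\sum_j\log|N_z(qx_j)|$ has second derivative $O(m^2)$. So (5.1) gives
$$
\operatorname{Var}|\mathbf l|=-\partial_\alpha^2\log\det G(\alpha)\big|_{\alpha=0}+O(m^2).
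$$

Let $p_j=\Phi'(\xi_j)$, and put $\mathbf A_{jl}=G_{jl}'(0)/p_j$ and $\mathbf B_{jl}=G_{jl}''(0)/p_j$. We have $\Phi'\asymp m$, and the higher derivatives of $\Phi$ are $O(m)$. Also $|\xi_{jl}|\asymp|j-l|/m$, and $|\xi_{jl}|$ is bounded away from $2\pi$. In this range $\gamma(\xi)-2/\xi$ is smooth and odd. Taylor expansion gives, for $j\neq l$,
$$
\mathbf A_{jj}=O(1),\qquad\mathbf A_{jl}=\frac1{\xi_{jl}}+O(|\xi_{jl}|),\qquad\mathbf B_{jj}=-\frac{p_j^2}{12}+O(m),\qquad\mathbf B_{jl}=O\big(\xi_{jl}^{-2}+m\big).
$$

Schur's test gives $\|\mathbf B\|\le Cm^2$. For $\delta$-separated points, the matrix $(\mathbf 1_{j\ne l}/\xi_{jl})$ has norm at most $\pi/\delta$ [MV]. Hence $\|\mathbf A\|\le Cm$.

Next, $G^{-1}\operatorname{diag}(p)=I+\mathbf R$, where $\mathbf R=G^{-1}[\kappa(\xi_{jl})]$. The matrix $[\kappa(\xi_{jl})]$ is positive semidefinite with trace $O(m)$, and $\|G^{-1}\|\le1/m$. So $\mathbf R$ has bounded trace norm. Therefore
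$$
\begin{aligned}
\operatorname{Var}|\mathbf l|&=\operatorname{tr}\big[((I+\mathbf R)\mathbf A)^2\big]-\operatorname{tr}\big[(I+\mathbf R)\mathbf B\big]+O(m^2)\\
&=\sum_j\frac{p_j^2}{12}-\sum_{j\ne l}\frac1{\xi_{jl}^2}+O(m^2).
\end{aligned}
$$

The trapezoid rule, applied to $\Phi(\xi_j)-\Phi(\xi_l)=2\pi(j-l)$, gives
$$
\frac1{\xi_{jl}^2}=\frac{p_j^2+p_l^2}{8\pi^2(j-l)^2}+O(1).
$$
Since $\sum_{l\in\mathbb Z\setminus\{j\}}(j-l)^{-2}=\pi^2/3$, the terms of order $m^3$ cancel. What remains is
$$
\operatorname{Var}|\mathbf l|=\sum_j\frac{p_j^2}{4\pi^2}\Big(\frac1j+\frac1{n+1-j}\Big)+O(m^2).
$$
By (3.3), $p_j=mZ+O(\min(j,n+1-j))$. The proposition follows. ∎

## 6. Saturation of the sum rule

From now on, $k$ ranges over the nonzero points of $\frac{2\pi}m\mathbb Z\cap(-\pi,\pi]$. Let
$$
\hat\phi_k=m^{-1/2}\sum_je^{-ikj}\phi_j,
$$
so that $S\hat\phi_k=e^{ik}\hat\phi_k$. Let $\nu_k$ be its spectral measure: $\nu_k$ gives each state the squared norm of the corresponding component of $\hat\phi_k$. Then $\mathbb E\phi_0^2=\frac1m\sum_k\nu_k(1)$.

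Write $H=\sum_jh_j$, where $h_jf(\eta)=a[\eta_j]f(\eta-\delta_j+\delta_{j-1})$. View $\ell^2(w)$ as a sector of a tensor product over the sites of $\mathbb Z_m$. Then $h_j$ acts on the sites $j-1$ and $j$, and $\|h_j\|\le a/(1-q)$. Also
$$
[H,\phi_j]=h_j-H/m. \tag{6.1}
$$

**Lemma 6.1.** *There are numbers $B_k\ge0$ with $\frac1m\sum_kB_k\le C$ such that*
$$
\nu_k(\omega)=\frac{v_m}2,\qquad\nu_k(\omega^3)\le Ck^2,\qquad\nu_k(|\lambda|^4)\le k^2B_k .
$$

*Proof.* The first quantity is the Dirichlet form of $\hat\phi_k$. Each jump changes $\hat\phi_k$ by $m^{-1/2}$ in modulus, and the total jump rate is $mv_m$.

For the second, let $J_j=(h_j-h_j^*)/2i$ and $\operatorname{Re}H=(H+H^*)/2$. We have $\sum_jJ_j\Psi=0$, so (6.1) gives $\omega\phi_j\Psi=-iJ_j\Psi$. Hence
$$
\nu_k(\omega^3)=\sum_je^{-ikj}f(j),\qquad f(j)=\langle J_0\Psi,\,\omega J_j\Psi\rangle .
$$
The vectors $iJ_j\Psi$ and the operator $\omega$ are real. So $f$ is real and even, and $\sum_jf(j)=0$. Moreover,
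$$
2f(j)=\langle\Psi,[J_0,[J_j,\operatorname{Re}H]]\Psi\rangle. \tag{6.2}
$$
This is bounded and vanishes for $|j|>2$. Therefore $\sum_jf(j)(\cos kj-1)\le Ck^2$.

For the third, put $\mathcal J_j=[h_j,h_{j+1}]$. By (6.1), $\lambda^2\phi_j\Psi=(\mathcal J_{j-1}-\mathcal J_j)\Psi$. Take $B_k=\|m^{-1/2}\sum_je^{-ikj}\mathcal J_j\Psi\|^2$. Parseval's identity gives $\frac1m\sum_kB_k\le\|\mathcal J_0\|^2\le C$. ∎

In particular,
$$
\nu_k\big((1+|\lambda|^2)\mathbf 1_{\mathsf L^c}\big)\le Ck^2B_k. \tag{6.3}
$$
The measure $\bar\nu_k=2\omega\nu_k/v_m$ is a probability measure. Define
$$
d=\begin{cases}1-|k|/P&\text{on }\mathsf L,\\ 1&\text{on }\mathsf L^c,\end{cases}\qquad\qquad D_k=\bar\nu_k(d).
$$
Thus $0\le d\le1$, and $d=0$ exactly on the states of $\mathsf L$ for which $P_+$ or $P_-$ vanishes.

**Proposition 6.2.** *We have*
$$
\nu_k(1)=\frac{Z^2}{2\pi|k|}(1-D_k)+O(1+k^2B_k),\qquad\frac1m\sum_k\frac{D_k}{|k|}\le C .
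$$

*Proof.* By (4.2), on $\mathsf L$ we have
$$
\frac1\omega=\frac{1-d}{|k|\operatorname{Im}\sigma}+O(1).
$$
Insert this into $\nu_k(\mathsf L)=\frac{v_m}2\bar\nu_k(\mathbf 1_{\mathsf L}/\omega)$, and use (2.4) and (6.3). This gives the first formula. Summing it over $k$ gives
$$
\mathbb E\phi_0^2=\frac{Z^2}{2\pi^2}\log m-\frac{Z^2}{2\pi m}\sum_k\frac{D_k}{|k|}+O(1).
$$
Now compare with Proposition 5.1. ∎

So $D_k$ is small on most scales. The next result rules out exceptional scales.

**Proposition 6.3.** *For each $\varepsilon>0$ there is $k_1>0$ such that, for all large $m$,*
$$
D_k\le\varepsilon+Ck^2B_k\qquad\text{whenever }|k|\le k_1 .
$$

*Proof.* Take a smooth radial probability density on the unit disc of $\mathbb C$ that is a convolution square. Let $\chi$ be its characteristic function. Then
$$
0\le\chi\le1,\qquad1-\chi(x)\le|x|^2,\qquad|x|^2\chi(x)\le C .
$$
For $0<\delta\le1$ put
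$$
X=\frac{\omega}{|k|\operatorname{Im}\sigma},\qquad F(k)=\bar\nu_k\big(X^2\chi(\lambda/\delta)\big).
$$

*Step 1: $F$ varies slowly.* We claim that, if $m\delta$ is large,
$$
|F(k)-F(k')|\le C|k-k'|/\delta+C\delta\qquad\text{for }|k|,|k'|\le\delta. \tag{6.4}
$$
As in Lemma 6.1,
$$
\nu_k\big(\omega^3\chi(\lambda/\delta)\big)=\sum_{-m/2<j\le m/2}f_\delta(j)(\cos kj-1),
$$
where $f_\delta(j)=\langle J_0\Psi,\omega\chi(\lambda/\delta)J_j\Psi\rangle$ is real and even.

Formula (6.2) holds for $f_\delta$ if $[J_j,\operatorname{Re}H]$ is replaced by an average of its conjugates under the unitaries $e^{i\operatorname{Re}(\bar\alpha H)/\delta}$, $|\alpha|\le1$. The exponents are nearest-neighbour Hamiltonians whose terms have norm $O(1/\delta)$. The Lieb–Robinson bound [LR, NOS] states that, after such a conjugation, bounded local operators at distance $|j|$ have a commutator of norm at most $Ce^{C/\delta-|j|}$. Its constants do not depend on the dimension of the site spaces. Hence
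$$
|f_\delta(j)|\le Ce^{C/\delta-|j|}.
$$

The function $(1-\cos kj)/(1-\cos k)$ is a trigonometric polynomial of degree less than $|j|$, bounded by $j^2$. So $\nu_k(\omega^3\chi)/(1-\cos k)$ is within $\delta$ of a trigonometric polynomial $\mathcal P$ of degree $N\le C/\delta$.

By Lemma 6.1, $|\mathcal P|\le C$ at all allowed $k$. Every real point is within $2\pi/m$ of such a $k$, modulo $2\pi$. Bernstein's inequality $\|\mathcal P'\|_\infty\le N\|\mathcal P\|_\infty$ therefore gives first $\|\mathcal P\|_\infty\le C$, and then $\|\mathcal P'\|_\infty\le C/\delta$. This proves (6.4).

*Step 2: one good scale.* Fix a large $M$. By Proposition 6.2 there is $k_1>0$, depending on $M$, such that for all large $m$ some $k'\in[k_1,M^{-2}]$ has $D_{k'}\le M^{-3}$. Take $\delta=Mk'$.

On $\mathsf L$ we have $X=(1+O(P))/(1-d)$, and $P\le2|k|$ when $d\le\frac12$. At momentum $k'$ we also have $X^2\chi\le CM^2$ for every state. Treating $d\le\frac12$ and $d>\frac12$ separately gives
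$$
X^2\chi\le1+CM^2d+Ck'.
$$
Hence $F(k')\le1+C/M$. By (6.4), $F(k)\le1+C/M$ for all $|k|\le k_1$.

*Step 3: conclusion.* The same two cases give $X^2\ge1+d-C|k|$ on $\mathsf L$. Therefore
$$
F(k)\ge1+D_k-C|k|-2\bar\nu_k(\mathsf L^c)-2\bar\nu_k\big((1-\chi)\mathbf 1_{\mathsf L}\big).
$$
On $\mathsf L$ we have $|\lambda|\le C\omega$. So the last term has size at most $C\delta^{-2}\nu_k(\omega^3)\le C/M^2$. With (6.3), this gives $D_k\le C/M+Ck^2B_k$. ∎

We collect the errors as
$$
\mathcal E_k=\frac{D_k}{|k|}+1+k^2B_k,\qquad\text{so that}\qquad\frac1m\sum_k\mathcal E_k\le C. \tag{6.5}
$$
For $\operatorname{Im}\Delta\ge0$ put $U_\Delta(k)=e^{ik\operatorname{Re}\Delta-|k|\operatorname{Im}\Delta}$. By (4.2), on $\mathsf L$,
$$
\big|\Pi-e^{ik\operatorname{Re}\Delta-P\operatorname{Im}\Delta}\big|\le CP,\qquad|\Pi-U_\Delta(k)|\le C(d+|k|)\,e^{-|k|\operatorname{Im}\Delta/4}. \tag{6.6}
$$
For the second bound, use $P-|k|\le2d|k|$ when $d\le\frac12$, and bound the two terms separately otherwise. Since $\omega\ge c|k|$ on $\mathsf L$, we conclude that, uniformly in $p\preceq p'$,
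$$
\Big|\nu_k(1)-\frac{Z^2}{2\pi|k|}\Big|+\nu_k\big(|\Pi-U_\Delta(k)|\big)\le C\mathcal E_k. \tag{6.7}
$$

## 7. Gaussianity

For real $g$ on $\mathbb Z_m$ put $\hat g(k)=\sum_jg_je^{ikj}$ and $\phi(g)=\sum_jg_j\phi_j$. Define
$$
(g,g')=\frac1m\sum_k\frac{Z^2}{2\pi|k|}\,\overline{\hat g(k)}\,\hat g'(k),\qquad W(g)=\exp\Big(i\phi(g)+\tfrac12(g,g)\Big).
$$
Let $U_\Delta$ act on $g$ as a Fourier multiplier.

Call a sequence $g=g^{(m)}$ *admissible* if $|\hat g|$ and $(g,g)$ are bounded and $\hat g$ is supported in $0<|k|\le k_0$, where $k_0\to0$. For such a sequence, Proposition 6.3 gives
$$
\frac1m\sum_k|\hat g(k)|^2\,\mathcal E_k\to0. \tag{7.1}
$$
Write $\|\cdot\|$ for the norm of $L^2(w\Psi^2)$. By (6.7) and (7.1), uniformly in $p\preceq p'$,
$$
\|\phi(g)\|^2=(g,g)+o(1),\qquad\|\Pi\phi(g)-\phi(U_\Delta g)\|\to0. \tag{7.2}
$$
If $\Delta-\Delta'$ is bounded, then $|U_\Delta-U_{\Delta'}|\le Ck_0$ on the support of $\hat g$. In that case
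$$
\|W(U_\Delta g)-W(U_{\Delta'}g)\|\to0. \tag{7.3}
$$

**Proposition 7.1.** *For admissible $g$, we have $\|\Pi W(g)-W(U_\Delta g)\|\to0$ uniformly in $p\preceq p'$. Also $\mathbb EW(g)\to1$.*

*Proof.* We first treat $\Pi=e^{T\mathcal L}$, with estimates uniform in $T$. Put $g^t=U_{t\sigma}g$. Let $\eta(t)$ be the stationary $\mathcal L$-chain, and let $N_j$ count the jumps of $y_j$. Consider the martingale
$$
M_t=\sum_j\int_0^tg_j^{T-t'}\big(dN_j(t')-\mathsf r_j\,dt'\big),\qquad0\le t\le T.
$$

*Step 1: martingale approximation.* The process $(e^{(T-t)\mathcal L}\phi(g))(\eta(t))$ is also a martingale. Let $\tilde M_T$ be its increment over $[0,T]$. The jumps of $M$ are those of $\phi(g^{T-t})(\eta(t))$. Computing the quadratic variation of the difference gives
$$
\mathbb E(\tilde M_T-M_T)^2=\frac2m\sum_k|\hat g(k)|^2\,\nu_k\Big(\omega\int_0^T|e^{t\lambda}-U_{t\sigma}(k)|^2\,dt\Big).
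$$
On $\mathsf L$ the time integral is at most $C(d+|k|)/|k|$, by (6.6). On $\mathsf L^c$ it is at most $1/\omega+C/|k|$, and $d=1$ there. So the $\nu_k$-integral is at most $C\mathcal E_k$. By (7.1) and (7.2),
$$
\phi(g)(\eta(T))=\phi(g^T)(\eta(0))+M_T+o(1)\qquad\text{in }L^2. \tag{7.4}
$$

*Step 2: the martingale is Gaussian.* Put $b_t=\sum_j(g_j^t)^2$. By Parseval's identity and (2.4),
$$
\mathcal V_T:=v_m\int_0^Tb_t\,dt=\frac{v_m}v\big((g,g)-(g^T,g^T)\big)\le C .
$$
We have $\mathsf r_j-v_m=\mathcal L\phi_j$. The Fourier transform of $(g^t)^2$ is bounded by $b_t$ and supported in $|k|\le2k_0$. Therefore
$$
\Big\|\sum_j(g^t_j)^2(\mathsf r_j-v_m)\Big\|^2\le\frac{b_t^2}m\sum_{|k|\le2k_0}\nu_k(|\lambda|^2)\le Ck_0b_t^2 .
$$
The last step uses $|\lambda|^2\le C\omega$ on $\mathsf L$, together with (6.3). Also $|g_j^t|\le Ck_0$. Hence
$$
\mathbb E\Big|\sum_j\mathsf r_j\big(e^{ig_j^t}-1-ig_j^t\big)+\frac{v_mb_t}2\Big|\le C\sqrt{k_0}\;b_t .
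$$
Apply Itô's formula to the bounded process $\exp\big(iM_t+\frac{v_m}2\int_0^tb_{T-t'}\,dt'\big)$. It gives
$$
\mathbb E\Big|\mathbb E\big[e^{iM_T+\mathcal V_T/2}\,\big|\,\eta(0)\big]-1\Big|\le C\sqrt{k_0}.
$$
With (7.4), this proves the claim for $e^{T\mathcal L}$ in $L^1$. It then holds in $L^2$ by boundedness. Letting $T\to\infty$ at fixed $m$ gives $\mathbb EW(g)\to1$.

*Step 3: general $\Pi$.* By the case just proved and (7.3),
$$
\int_0^1\|(e^{t\mathcal L}-1)W(g)\|^2\,dt\to0 .
$$
For each $\varepsilon>0$, the integral $\int_0^1|e^{t\lambda}-1|^2dt$ is bounded below on $\{|\lambda|>\varepsilon,\ \operatorname{Re}\lambda\le0\}$. So the spectral projection of $W(g)$ onto $\{|\lambda|>\varepsilon\}$ tends to zero.

Choose $T\ge0$ and $j\in\mathbb Z$ such that $\Delta-j-T\sigma\in[0,1)$. By (6.6), the eigenvalues of the contractions $\Pi$ and $S^je^{T\mathcal L}$ differ by $O(\varepsilon)$ on $\{|\lambda|\le\varepsilon\}$. Hence
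$$
\Pi W(g)=S^je^{T\mathcal L}W(g)+o(1)=W(U_{j+T\sigma}\,g)+o(1).
$$
Now apply (7.3). ∎

**Corollary 7.2.** *Fix $N$. Let $g_1,\dots,g_N$ be admissible, and let $p_l=(0,r_l,t_l)$ satisfy $p_1\preceq\dots\preceq p_N$. The points may depend on $m$. Then $X=\sum_l\phi(g_l)(r_l,t_l)$ satisfies*
$$
\operatorname{Var}X=\sum_l(g_l,g_l)+2\sum_{l<l'}\big(g_l,\,U_{\zeta(p_{l'})-\zeta(p_l)}\,g_{l'}\big)+o(1),\qquad\mathbb Ee^{iX}=e^{-\operatorname{Var}X/2}+o(1).
$$

*Proof.* The first formula follows from (7.2). For the second, integrate out the rows in the order $p_N,\dots,p_1$. At each step use the Markov property, Proposition 7.1, and the identity $W(g)W(g')=e^{-(g,g')}W(g+g')$. ∎

## 8. Proofs of Theorems 2, 3 and 4

We first bound the low frequencies. Let $p\preceq p'$ with $|p-p'|\le C\ell$. By (4.2), $|1-\Pi|\le C\ell\omega$ on $\mathsf L$. So for $\varepsilon\le1$, the frequencies $|k|\le\varepsilon/\ell$ contribute
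$$
\frac2m\sum_{|k|\le\varepsilon/\ell}\nu_k(1-\operatorname{Re}\Pi)\le C\varepsilon \tag{8.1}
$$
to the variance of $\phi(p)-\phi(p')$. Here we used Lemma 6.1 and (6.3).

**Proof of Theorem 2.** We may assume $p\preceq p'$. Put $x=e^{2\pi i\Delta/m}$, so that $|x|\le1$. By (6.5) and (6.7),
$$
\operatorname{Var}\big(\phi(p)-\phi(p')\big)=\frac{Z^2}{\pi^2}\sum_{1\le l\le m/2}\frac{1-\operatorname{Re}x^l}l+O(1)=\frac{Z^2}{\pi^2}\log\big(1+m|1-x|\big)+O(1).
$$
Since $\operatorname{Im}\Delta\asymp|r-r'|+|t-t'|$ and $|j-j'|\le m/2$, we have $m|1-x|\asymp\min(\ell,m)$. Adding the uncorrelated term (4.1) gives the variance formula.

Now let $\ell\to\infty$ with $\ell\le m$. By (4.1) and (8.1), the mean $\bar y$ and the frequencies $|k|\le1/\ell$ contribute $O(1)$ to the variance. By (6.7), the frequencies $|k|\ge1/\log\ell$ contribute $O(\log\log\ell)$. The rest, divided by $\sqrt{\log\ell}$, is a variable as in Corollary 7.2 with $N=2$. So is every fixed multiple of it. This proves the central limit theorem. ∎

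**Proof of Theorem 3.** For each $x_2$ put
$$
g_j^{x_2}=\int_{j/\ell}^{(j+1)/\ell}f(x_1,x_2)\,dx_1 .
$$
Summation by parts gives $|\hat g^{x_2}(k)|\le C/(1+\ell|k|)$. Fix $\varepsilon>0$, and split $\int fY_\ell$ into four parts.

1. *The mean $\bar y$.* Since $\int f=0$, this part is an integral of increments. By (4.1), its variance is $O(\ell/m)$.
2. *Frequencies $|k|\le\varepsilon/\ell$.* For the same reason, (8.1) bounds the variance by $C\varepsilon$.
3. *Frequencies $|k|\ge1/(\varepsilon\ell)$.* By (6.5), (6.7) and the decay of $\hat g^{x_2}$, the variance is at most $C\varepsilon^2$.
4. *The remaining band.* Here the test functions are admissible.

The fourth part is the integral over $x_2$ of a process indexed by $x_2$. By Corollary 7.2, this process has asymptotically Gaussian finite-dimensional distributions. By (6.7) and (7.1), its covariance converges uniformly to a continuous function. So the integral is approximated in $L^2$ by Riemann sums, uniformly for large $m$.

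Since $\ell/m\to0$, the sums over $k$ become integrals. The fourth part therefore converges, together with its variance, to a centred Gaussian of variance
$$
\frac{Z^2}{2\pi^2}\iint f(x)f(x')\int_\varepsilon^{1/\varepsilon}\Big(e^{-k|\operatorname{Im}\Delta|}\cos(k\operatorname{Re}\Delta)-e^{-k}\Big)\frac{dk}k\,dx\,dx',
$$
where $\Delta=\zeta(x')-\zeta(x)$. The term $e^{-k}$ may be inserted because $\int f=0$.

As $\varepsilon\to0$, the inner integral tends to $-\log|\Delta|$ and is bounded by $C+C\big|\log|\Delta|\big|$. The map $x\mapsto\zeta(x)$ is bi-Lipschitz, so dominated convergence finishes the proof. ∎

**Proof of Theorem 4.** We first control long pushes. Let $\mathsf p_l$ be the Gibbs probability that $y(0,l)=y(0,0)$. Theorem 2 and Chebyshev's inequality give
$$
\mathsf p_l\le C\frac{\log l}{l^2}+\frac C{ml}\qquad(l\ge2).
$$
The same event forces $\bar y(l)-\bar y(0)\le n$. The increments of $\bar y$ are independent, lie in $[0,\rho]$, and have mean $s_m$. So Hoeffding's inequality gives $\mathsf p_l\le e^{-cl}$ for $l>m^2$.

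By stationarity, the probability that a given site is pushed before time $t$ by a ring more than $L$ rows below it is at most
$$
\frac t{1-q}\sum_{l>L}\mathsf p_l\le Ct\Big(\frac{\log L}L+\frac{\log m}m\Big). \tag{8.2}
$$

Now record the following data: the initial heights pinned at the origin, the marked clocks, and for each ring the number in $\{0,1,\dots,\infty\}$ of heights that it raises. These data are tight in the local topology, because the initial gradients are nonnegative and have bounded means.

By (8.2), the heights in a bounded space-time region are determined by the data within bounded distance, with probability close to one uniformly for large $m$. So along any convergent subsequence, the heights converge jointly with the data. The limit obeys the update rule at every ring and has no other jumps.

Stationarity, translation invariance and the finite-range Gibbs property pass to the limit. So do the slope and the speed, since the increments have bounded second moments.

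Finally, Theorems 2 and 3 allow $m$ to be arbitrarily large compared with $\ell$. A diagonal argument therefore transfers their convergences in law to the limit process. ∎
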